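\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\edge}[1]{\langle #1\rangle}

\title[Orbit Equivalence at Slow Rates]
{Rigidity for Orbit Equivalence at Arbitrarily Slow Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the theorems of Dye and of Ornstein and Weiss, any two free ergodic probability preserving actions of an infinite, finitely generated amenable group are orbit equivalent. For a given pair, the cocycles are $\varphi$-integrable for some function $\varphi$ tending to infinity. We prove that no single $\varphi$ works for all pairs, however slowly it grows. In particular, given any $\varphi$, there is a continuum of rigid, weak mixing transformations, no two of which are $\varphi$-integrably orbit equivalent. For every such group and every value of the entropy, we construct a large family of actions on which $\varphi$-integrable orbit equivalence coincides with conjugacy. It follows that $\varphi$-integrable orbit equivalence is complete analytic and cannot be classified by countable structures. The construction adapts the alternation of independent stages and rigidity stages used by Adams for slow entropy.
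\end{abstract}

\maketitle

\section{Introduction}
The study of orbit equivalence began with Dye \cite{Dy}, who proved that all ergodic invertible measure preserving transformations of a standard nonatomic probability space are orbit equivalent. Ornstein and Weiss \cite{OW} extended this to free ergodic actions of infinite amenable groups. Quantitative orbit equivalence asks how large the cocycles of such an equivalence have to be; see \cite{DKLT} for a general account. Call $\varphi:[0,\infty)\to[0,\infty)$ a \emph{rate} if it is nondecreasing and unbounded. Roughly, an orbit equivalence is $\varphi$-integrable if $\varphi$ of the length of each of its two cocycles is integrable.

For transformations, Belinskaya \cite{Be} showed that the linear rate forces conjugacy up to time reversal. In \cite{CJLT}, this is shown to fail for every sublinear rate. Following Austin \cite{Au}, Kerr and Li \cite{KL} proved a theorem which implies that entropy is preserved when $\varphi$ is at least logarithmic. Correia \cite{Co} showed that entropy is no longer preserved slightly below the logarithm. Also, any two odometers \cite{NP}, and more generally any two rank-one transformations \cite{CP}, are $\varphi$-integrably orbit equivalent for every sublinear rate.

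As observed in \cite{CJLT}, each pair of ergodic transformations is $\varphi$-integrably orbit equivalent for some rate depending on the pair. This leaves the problem of whether Dye's theorem has a quantitative form.

\medskip
\noindent
Question. Is there a rate $\varphi$ such that every two ergodic transformations are $\varphi$-integrably orbit equivalent?
\medskip

\noindent
Whether these relations are trivial is asked in the introduction of \cite{Co}. Entropy settles the matter for rates that are at least logarithmic. To our knowledge, the literature contains no obstruction for slower rates such as $\log\log n$. We show that the answer is no.

\begin{thm}\label{thm-Z}
For every rate $\varphi$, there is a continuum of rigid, weak mixing transformations of zero entropy, no two of which are $\varphi$-integrably orbit equivalent.
\end{thm}

The same phenomenon occurs for every infinite, finitely generated amenable group, and over every free ergodic action. It also survives composition. Say that two actions are \emph{$\varphi$-linked} if they are joined by a finite chain of $\varphi$-integrable orbit equivalences, where the intermediate terms may be free actions of arbitrary finitely generated groups. Let $\mathcal G$ be the space of directed graphs on $\N$ with no loops and no isolated vertices.

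\begin{thm}\label{thm-main}
Let $\beta$ be a free ergodic action of an infinite, finitely generated amenable group $G$, and let $\varphi$ be a rate. There is a Borel family of free ergodic extensions $T_{\Lambda,t}$ of $\beta$, indexed by $\Lambda\in\mathcal G$ and $t\in[0,1]^{\N}$, for which the following are equivalent:
\begin{enumerate}
\item $T_{\Lambda,t}$ and $T_{\Lambda',t'}$ are conjugate;
\item they are $\varphi$-integrably orbit equivalent;
\item they are $\varphi$-linked;
\item $\Lambda$ is isomorphic to $\Lambda'$ and $\sum_k|t_k-t'_k|<\infty$.
\end{enumerate}
Each $T_{\Lambda,t}$ has the same entropy as $\beta$, is weak mixing if $\beta$ is, and is rigid if $\beta$ is. None is $\varphi$-linked to $\beta$.
\end{thm}

Thus a prescribed rate, however weak, can force orbit equivalent amenable actions to be conjugate. This has consequences for classification. Conjugacy of ergodic transformations is not classifiable by countable structures \cite{FW} and is not Borel \cite{FRW}. Kakutani equivalence is not Borel either \cite{GK}. Results of both kinds hold for orbit equivalence of actions of nonamenable groups \cite{IKT,GL}. For an amenable group orbit equivalence has a single class, but any rate changes the picture.

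\begin{thm}\label{thm-class}
Let $G$ be infinite, finitely generated and amenable, let $\varphi$ be a rate, and let $h\in[0,\infty]$. On the free ergodic $G$-actions of entropy $h$, the set of $\varphi$-integrably orbit equivalent pairs is complete analytic. No equivalence relation lying between conjugacy and the relation of being $\varphi$-linked is Borel, and none is classifiable by countable structures.
\end{thm}

Our starting point is the construction of Adams \cite{Ad} of rigid transformations with infinite lower slow entropy. Given a rate in advance, he alternates independent cutting and stacking, which creates many names far apart in the Hamming metric, with rigidity stages, which repeat each name. He makes the independent stages long enough to beat the rate. We make the rigidity stages long enough to beat it. An orbit equivalence with the given rate can then permute the letters within a repeated word, but it cannot mix different words. Accordingly, we replace his count of Hamming balls by a count which ignores the order of the letters.

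Three other ideas are borrowed. The reason for ignoring the order comes from Vershik's theory of filtrations \cite{Ve} and an example of Tsirelson, as discussed in the final section. Random words were used to exclude unwanted isomorphisms in \cite{FRW}. Moving between amenable groups by an orbit equivalence defined on a factor is the method of \cite{RW}.

\section{Preliminaries}
We fix notation and then reduce $\varphi$-integrability to a statement about finite pieces of orbits.

\subsection{Definitions}
All actions are free, measure preserving actions on standard probability spaces, and null sets are ignored. Each finitely generated group carries a finite symmetric generating set and its word length $|\cdot|$. The ball of radius $n$ in $G$ is $B_n$. We write $\N=\{1,2,\ldots\}$ and $[N]=\{1,\ldots,N\}$. An action on $(X,\mu)$ is \emph{rigid} if there are $g_k$ with $|g_k|\to\infty$ and $\mu(g_kA\triangle A)\to0$ for every measurable $A$.

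An \emph{orbit equivalence} from an action of $G$ on $(X,\mu)$ to an action of $G'$ on $(X',\mu')$ is an isomorphism of measure spaces $\Theta$ taking orbits onto orbits. Its cocycle is defined by $\Theta(gx)=c(g,x)\Theta(x)$. It is \emph{$\varphi$-integrable} if, for some $C>0$ and every generator $s$ of $G$,
\[
\int_X\varphi\big(|c(s,x)|/C\big)\,d\mu<\infty,
\]
and the same holds for the cocycle of $\Theta^{-1}$. Some authors require $C=1$. That relation lies between conjugacy and ours, and the three theorems hold for it with the same proofs.

\subsection{Supporting lemmas}
\begin{lem}\label{lem-rate}
For every rate $\varphi$, there is $R:\N\to\N$ with the following property. If $c$ is the cocycle of a composition of finitely many $\varphi$-integrable orbit equivalences, then for all sufficiently large $n$,
\begin{equation}\label{eq-rate}
\mu\{x:|c(g,x)|>R(n)\text{ for some }g\in B_n\}\le 1/n .
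\end{equation}
\end{lem}
\begin{proof}
Choose a nondecreasing $R_1$ with $R_1(n)\ge n$ and $\varphi(R_1(n)/n^2)\ge n^n$. Consider a single $\varphi$-integrable orbit equivalence, and let $n\ge C$. Suppose $|c(g,x)|>R_1(n)$ for some $g\in B_n$. By the cocycle identity, $|c(s,g'x)|>R_1(n)/n$ for some generator $s$ and some $g'\in B_n$. Hence $\varphi(|c(s,g'x)|/C)\ge n^n$. By Markov's inequality, this happens on a set of measure $O(|B_n|n^{-n})$. Since $|B_n|$ grows at most exponentially, (\ref{eq-rate}) holds with $R_1$ for large $n$.

Put $R_{j+1}(n)=R_1(R_j(2n))$. By induction, (\ref{eq-rate}) holds with $R_j$ for a composition of $j$ equivalences and all large $n$. Indeed, the two exceptional sets in the inductive step have measures at most $1/(2n)$ and $1/R_j(2n)\le 1/(2n)$. Take $R(n)=\max_{j\le n}R_j(n)$.
\end{proof}

Now fix $G$, $\beta$ and $\varphi$ as in Theorem \ref{thm-main}. Let $\Gamma_m=(\Z/2\Z)^m$ act on $\{0,1\}^\N$ by addition in the first $m$ coordinates, and let $\Gamma=\bigcup_m\Gamma_m$. By \cite{OW}, any two free ergodic actions of countably infinite amenable groups are orbit equivalent. So we may assume that $\beta$ acts on $Y=\{0,1\}^\N$ with the fair coin measure $\nu$, and has the same orbits as $\Gamma$.

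Let $(X,\mu)$ be any extension of $\beta$. Since $\beta$ is free, each orbit in $X$ projects bijectively onto an orbit in $Y$. Thus $\Gamma$ lifts to a free measure preserving action on $X$ having the same orbits as $G$. We call $[x]_m=\Gamma_mx$ the \emph{$m$-block} of $x$. When two extensions $X$ and $X'$ are $\varphi$-linked, we identify their measure spaces through the composed orbit equivalence, and write $[x]'_m$ for the blocks of $X'$. This identification need not respect the projections to $Y$.

\begin{lem}\label{lem-blocks}
There is a function $m\mapsto m^+>m$, depending only on $\beta$ and $\varphi$, with the following property. For any two $\varphi$-linked extensions of $\beta$ and all sufficiently large $m$, each of the inclusions
\[
[x]_m\subset[x]'_{m^+},\qquad [x]'_m\subset[x]_{m^+}
\]
holds outside a set of measure at most $2^{-m}$.
\end{lem}
\begin{proof}
Choose $n\ge3\cdot2^m$ such that $\Gamma_my\subset B_ny$ outside a set of measure at most $2^{-m}/3$. Then choose $m^+>m$ such that $B_{R(n)}y\subset\Gamma_{m^+}y$ outside a set of measure at most $2^{-m}/3$. These inclusions lift to every extension of $\beta$. Combine them with Lemma \ref{lem-rate}, applied to the composed orbit equivalence and to its inverse.
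\end{proof}

\section{Words which stay apart under permutations}
The words constructed in this section do not depend on $G$, $\beta$ or $\varphi$. Put
\[
r_1=2^{100},\qquad r_{k+1}=r_k^{\,k+5},\qquad N_{k-1}=r_k^2\qquad(k\ge1).
\]
Fix $k\ge1$ and abbreviate $r=r_k$, $N=N_{k-1}=r^2$ and $M=N_k=N^{k+5}$. We have
\begin{equation}\label{eq-num}
\log_2r\ge50\cdot2^k\qquad\text{and}\qquad M^{k+5}\le2^{r/2}.
\end{equation}
The first inequality follows by induction. The second holds because $\log_2M^{k+5}=2(k+5)^2\log_2r\le2(\log_2r)^3$.

\subsection{Words indexed by labeled graphs}
Call a map $[M]\to[N]$ \emph{balanced} if each fiber has $M/N$ points. Suppose we are given balanced maps
\[
\sigma_i,\quad\tau_{u,v,i}\qquad(0\le i<2r,\ \ u,v\in[M]).
\]
Let $A_k=[N_k]^3$. Each $d=(u,v,b)\in A_k$ determines a word of length $2r$ over $A_{k-1}$, whose letters are
\[
d[i]=\big(\sigma_i(u),\sigma_i(v),\tau_{u,v,i}(b)\big),\qquad0\le i<2r .
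\]

By a \emph{graph} we mean a finite or countable directed graph $\Lambda=(V,E)$ without loops or multiple edges. The empty graph is allowed, and a subgraph contains the endpoints of its edges. Put $|\Lambda|=|V|+|E|$. Let
\[
\Omega_k(\Lambda)=[N_k]^{V\sqcup E}
\]
be the space of labelings of $\Lambda$, with the uniform product measure. For $a\in\Omega_k(\Lambda)$ and an edge $e=(v,w)$, the \emph{edge triple}
\[
a\edge e=(a(v),a(w),a(e))
\]
is uniformly distributed in $A_k$. Define $a[i]\in\Omega_{k-1}(\Lambda)$ by
\[
a[i](v)=\sigma_i(a(v)),\qquad a[i](e)=\tau_{a(v),a(w),i}(a(e)).
\]
Then $a[i]\edge e=a\edge e[i]$, and the map $a\mapsto a[i]$ commutes with restriction to subgraphs. It is also measure preserving. Indeed, the new vertex labels are independent and uniform, and given all the old vertex labels, so are the new edge labels.

Let $\Delta$ be a finite graph and let $\Psi:\Omega_{k-1}(\Delta)\to A_{k-1}$ be any map. For $a\in\Omega_k(\Delta)$, put
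\[
\Sigma_\Psi(a)=\{\Psi(a[i]):0\le i<2r\}.
\]
We say that $a$ \emph{imitates} $d\in A_k$ through $\Psi$ if $d$ is not an edge triple of $a$, and yet $d[i]\in\Sigma_\Psi(a)$ for at least $r/4$ values of $i$.

\subsection{Independent choice of the words}
\begin{prop}\label{prop-words}
The balanced maps can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] For every finite graph $\Delta$ and all $i\ne j$, the law of $(a[i],a[j])$, for uniform $a\in\Omega_k(\Delta)$, is within $|\Delta|/N$ in $\ell^1$ of the uniform law on $\Omega_{k-1}(\Delta)^2$.
\item[(b)] For distinct $d,d'\in A_k$, at most $2^{-k}r$ positions of the list
\[
d[0],\ldots,d[2r-1],d'[0],\ldots,d'[2r-1]
\]
carry a letter which occurs more than once in the list.
\item[(c)] Let $|\Delta|\le k$ and $\Psi:\Omega_{k-1}(\Delta)\to A_{k-1}$. Let $a\in\Omega_k(\Delta)$ and $d\in A_k$ be uniform random variables with an arbitrary joint law. Then $a$ imitates $d$ through $\Psi$ with probability at most $2^{-k}$.
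\end{enumerate}
\end{prop}
\begin{proof}
Choose all the maps independently and uniformly among balanced maps. If at most $M/2$ values of one such map have been exposed, its value at a new argument equals any specified element of $[N]$ with conditional probability at most $(M/N)/(M/2)=2/N$.

For (a), let $(f,f')$ be one of the pairs $(\sigma_i,\sigma_j)$ or $(\tau_{u,v,i},\tau_{u,v,j})$ with $i\ne j$, and let $p,p'\in[N]$. Hoeffding's inequality for sampling without replacement \cite{Ho} states that a proportion observed in a sample of size $n$ differs from its mean by more than $s$ with probability at most $2e^{-2ns^2}$. Apply it to the proportion of $f^{-1}(p)$ on which $f'=p'$, with $n=M/N$ and $s=N^{-2}$. Outside an event of probability at most $2e^{-2N^k}\le2^{-r}$, we get
\[
\Big|\frac{\#\{b:f(b)=p,\ f'(b)=p'\}}{M}-\frac1{N^2}\Big|\le\frac1{N^3}.
\]
There are at most $M^4$ choices of $f,f',p,p'$. By (\ref{eq-num}), all these inequalities hold with probability at least $1-2^{-r/2}$. In that case, every pair $(f,f')$ has law within $1/N$ of uniform. Conditioning on the vertex labels and adding the errors over the edges and the vertices gives (a).

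For (b), expose the third coordinates of the $4r$ letters in order. Since $d\ne d'$, no map is evaluated twice at the same argument. Each value therefore repeats an earlier one with conditional probability at most $4r\cdot2/N=8/r$. If (b) fails for $d,d'$, there are at least $2^{-k-1}r$ such repetitions. By (\ref{eq-num}), this has probability at most
\[
2^{4r}(8/r)^{2^{-k-1}r}\le2^{-r}.
\]
There are at most $M^6$ pairs, so (b) fails with probability at most $2^{-r/2}$.

For (c), let $L=N^k$. Call a list of pairs $(a_j,d_j)\in\Omega_k(\Delta)\times A_k$ \emph{separated} if the $d_j$ are distinct and no $d_j$ is an edge triple of any $a_{j'}$. Fix $\Delta$, $\Psi$ and a separated list of length $L$. First expose all the maps $\sigma_i$, and those values of the maps $\tau_{u,v,i}$ which are needed to compute every $a_j[i]$. This determines the sets $\Sigma_\Psi(a_j)$. Next expose the third coordinates of the letters $d_j[i]$. Since the list is separated, each is a new evaluation. In total, at most $(k+1)L\le M/2$ values of any one map $\tau_{u,v,i}$ are exposed. Hence each event $d_j[i]\in\Sigma_\Psi(a_j)$ has conditional probability at most $2r\cdot2/N=4/r$. The probability that $a_j$ imitates $d_j$ for every $j$ is at most
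\[
\big(2^{2r}(4/r)^{r/4}\big)^L\le2^{-rL}.
\]
Up to isomorphism, there are at most $(k+1)2^{k^2}\le M$ graphs $\Delta$. For each, there are at most $N^{3L}\le M^L$ maps $\Psi$ and at most $M^{(k+3)L}$ lists. The total number of choices is at most $M^{(k+5)L}\le2^{rL/2}$. So, with probability at least $1-2^{-r/2}$, no $\Delta$ and $\Psi$ admit a separated list of $L$ imitating pairs.

The three failure probabilities add up to less than one. Fix maps avoiding all three failures. Given $\Delta$ and $\Psi$, take a maximal separated list of imitating pairs $(a_j,d_j)$. Its length is less than $L$. If $a$ imitates $d$, maximality implies that $d$ is some $d_j$, or $d$ is an edge triple of some $a_j$, or some $d_j$ is an edge triple of $a$. For uniform $a$ and $d$, these events have total probability at most $(2k+1)L/M^3\le2^{-k}$. This proves (c).
\end{proof}

For the rest of the paper, we fix such maps for every $k$.

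\section{A family of actions for a given rate}
The coordinates of $Y$ are divided into consecutive intervals, used alternately for two kinds of stages. We define integers $\ell_k<n_k<m_k<\ell_{k+1}$ inductively, starting from $\ell_1=0$. They do not depend on $\Lambda$ or $t$.

\subsection{Independent stage}
Put $n_k=\ell_k+\log_2r_k$. For $t\in[0,1]^\N$, let
\[
j_k=\lfloor t_kr_k\rfloor,\qquad J_k=\{j_k,\ldots,j_k+r_k-1\}\subset\{0,\ldots,2r_k-1\}.
\]
The coordinates $y_{\ell_k+1},\ldots,y_{n_k}$ are the binary digits of a residue modulo $r_k$. Let $\xi_k(y)$ be the element of $J_k$ with this residue. It selects a letter from a word of stage $k$.

\subsection{Rigidity stage}
Put $m_k=n_k^+$, with the function from Lemma \ref{lem-blocks}. Choose a term $F_k$ of a fixed F\o lner sequence of $G$, later than those already used, with $|F_k|\ge k\log N_k$. If $\beta$ is rigid, choose $g_k$ with $|g_k|\ge k$ such that $y$ and $g_ky$ have the same first $m_k$ coordinates outside a set of measure at most $1/k$. Otherwise, let $g_k$ be the identity. Finally, choose
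\[
\ell_{k+1}\ge m_k^+
\]
so large that
\begin{equation}\label{eq-folner}
\nu\big\{y:F_ky\cup\{g_ky\}\subset\Gamma_{\ell_{k+1}}y\big\}\ge1-1/k .
\end{equation}
The coordinates from $n_k+1$ to $\ell_{k+1}$ select nothing. They only repeat the word already built.

\subsection{The actions}
For a graph $\Lambda$ and $t\in[0,1]^\N$, let
\[
X=X_{\Lambda,t}=\Big\{(y,a_0,a_1,\ldots)\in Y\times\prod_{k\ge0}\Omega_k(\Lambda):\ a_{k-1}=a_k[\xi_k(y)]\text{ for all }k\ge1\Big\}.
\]
Since the maps $a\mapsto a[i]$ preserve measure, the fiber over $y$ carries a unique probability $\mu_y$ under which every $a_k$ is uniform. Put $\mu=\int\mu_y\,d\nu$.

For $g\in G$, we have $\xi_k(gy)=\xi_k(y)$ for all large $k$. Define the image of $(y,(a_k))$ under $g$ to be the unique point over $gy$ with the same $a_k$ for all large $k$. This carries $\mu_y$ to $\mu_{gy}$, and so defines a measure preserving action $T_{\Lambda,t}$. It extends $\beta$ and is therefore free. The empty graph gives $\beta$ itself. By construction,
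\begin{equation}\label{eq-basic}
\begin{aligned}
&a_k\text{ is constant on each $\ell_{k+1}$-block, and}\\
&\xi_k\text{ takes every value in $J_k$ equally often on each $n_k$-block.}
\end{aligned}
\end{equation}

When $\beta$ is the dyadic odometer and $\Lambda$ is finite, this is a cutting and stacking construction. The column labeled $a\in\Omega_k(\Lambda)$ is formed by stacking subcolumns of the columns $a[i]$, $i\in J_k$. It is then cut into $2^{\ell_{k+1}-n_k}$ equal pieces, which are stacked on one another.

For $\Lambda\in\mathcal G$, give every non-edge the label $1$. All the spaces $X_{\Lambda,t}$ then lie in one standard Borel space, and the formulas for the measure and the action are Borel in $(\Lambda,t)$. Identify that space with $[0,1]$ and apply the distribution function of the nonatomic measure $\mu$. We obtain a Borel map from $\mathcal G\times[0,1]^\N$ to the space of Lebesgue measure preserving $G$-actions on $[0,1]$, with its weak topology.

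For a finite subgraph $\Delta\subset\Lambda$, let $\B_k(\Delta)$ be the finite algebra generated by $y_1,\ldots,y_{m_k}$ and $a_k|_\Delta$. These algebras increase with $k$ and $\Delta$, and together they generate the $\sigma$-algebra of $X$. The group $\Gamma_{m_k}$ permutes the atoms of $\B_k(\Delta)$.

\begin{prop}\label{prop-erg}
The action $T_{\Lambda,t}$ is ergodic and has the same entropy as $\beta$. It is weak mixing if $\beta$ is, and rigid if $\beta$ is.
\end{prop}
\begin{proof}
Let $f$ be real and $\B_l(\Delta)$-measurable with $|f|\le1$, and let $k>l$. The average of $f$ over $\ell_k$-blocks is a function $\bar f(a_{k-1}|_\Delta)$. The average over $n_k$-blocks is therefore
\[
\frac1{r_k}\sum_{i\in J_k}\bar f\big((a_k|_\Delta)[i]\big).
\]
By Proposition \ref{prop-words}(a), its variance is at most $1/r_k+|\Delta|/N_{k-1}$, which tends to zero. Thus the conditional expectation of $f$ on the invariant sets is constant. Such functions span a dense subspace of $L^2$, so the action is ergodic.

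The relatively independent product $X\times_YX$ is $X_{\Lambda\sqcup\Lambda,t}$, so it is ergodic too. That is, $X$ is a relatively weak mixing extension of $Y$. Such an extension of a weak mixing action is weak mixing \cite[Chapter 9]{Gl}.

Let $P$ be the partition into atoms of $\B_l(\Delta)$, and let $k\ge l$. On the set in (\ref{eq-folner}), the $P$-name along $F_k$ is determined by $y$ and $a_k|_\Delta$. Hence
\[
H\Big(\bigvee_{g\in F_k}g^{-1}P\ \Big|\ Y\Big)\le|\Delta|\log N_k+\frac{|F_k|\log|P|}{k}=o(|F_k|).
\]
So the entropy relative to $\beta$ is zero. The entropy of an extension is the entropy of the base plus the relative entropy \cite{WZ}, and the claim about entropy follows.

If $\beta$ is rigid, then $x$ and $g_kx$ lie in the same atom of $\B_k(\Delta)$ outside a set of measure at most $2/k$. Thus $T_{\Lambda,t}$ is rigid along $(g_k)$.
\end{proof}

From now on, a prime marks objects belonging to a second pair of parameters $(\Lambda',t')$.

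\begin{prop}\label{prop-conj}
If $\Lambda\cong\Lambda'$ and $\sum_k|t_k-t'_k|<\infty$, then $T_{\Lambda,t}$ and $T_{\Lambda',t'}$ are conjugate.
\end{prop}
\begin{proof}
A graph isomorphism only renames coordinates, so assume $\Lambda=\Lambda'$. We have
\[
\nu\{\xi_k\ne\xi'_k\}=|j_k-j'_k|/r_k\le|t_k-t'_k|+1/r_k .
\]
By the Borel--Cantelli lemma, for almost every $y$, $\xi_k(y)=\xi'_k(y)$ for all large $k$. Send $(y,(a_k))$ to the unique point of $X'$ over $y$ with the same $a_k$ for all large $k$. This map is invertible, carries $\mu_y$ to $\mu'_y$, and commutes with the actions.
\end{proof}

\section{Recovering the parameters from an orbit equivalence}
Assume that $T_{\Lambda,t}$ and $T_{\Lambda',t'}$ are $\varphi$-linked, and identify their measure spaces. Fix an edge $e$ of $\Lambda$ and put
\[
d_k=a_k\edge e\in A_k,\qquad\text{so that}\qquad d_{k-1}=d_k[\xi_k].
\]
We will show that $d_k$ eventually equals the triple of one fixed edge of $\Lambda'$.

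\subsection{Averaging inside a rigidity stage}
Call the sets $[x]'_{m_k}$ the \emph{$k$-cells}. In this section, $\Gamma_{m_k}$ always acts through $X'$, so that its orbits are the $k$-cells. Let
\[
Z_k=\big\{x:[x]_{n_k}\subset[x]'_{m_k}\subset[x]_{\ell_{k+1}}\big\}.
\]
By Lemma \ref{lem-blocks}, there is $k_0$ such that for $k\ge k_0$,
\[
\mu(X\setminus Z_k)\le2^{-n_k}+2^{-m_k}\le2^{-k}.
\]
Let $C$ be a $k$-cell. By (\ref{eq-basic}), $a'_k$ is constant on $C$. If $C$ meets $Z_k$, then $a_k$ is constant on $C$ as well. Moreover, $C\cap Z_k$ is a union of $n_k$-blocks of $X$. Indeed, for $x\in Z_k$, the three sets in the definition of $Z_k$ are unchanged when $x$ is replaced by another point of $[x]_{n_k}$. Consequently,
\begin{equation}\label{eq-equi}
\#\{x\in C\cap Z_k:\xi_k(x)=i\}\le|C|/r_k\qquad(i\in J_k).
\end{equation}

\begin{lem}\label{lem-avg}
Let $k\ge k_0$. Let $\lambda$ be a probability on $X\times X$ with both marginals $\mu$, invariant under the diagonal action of $\Gamma_{m_k}$. Let $\Sigma=\Sigma(x,z)\subset A_{k-1}$ be a measurable function of $a_k(x),a'_k(x),a_k(z),a'_k(z)$. Then
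\[
\lambda\{d_{k-1}(x)\in\Sigma\}\le\int\frac{\#\{i\in J_k:d_k(x)[i]\in\Sigma\}}{r_k}\,d\lambda+4\cdot2^{-k}.
\]
\end{lem}
\begin{proof}
Denote the integrand by $\theta$, so $0\le\theta\le1$. An orbit $O$ of the diagonal action projects bijectively onto a $k$-cell in each coordinate. Put $O^*=O\cap(Z_k\times Z_k)$. If $O^*$ is nonempty, then $d_k(x)$, $\Sigma$ and $\theta$ are constant on $O$. By (\ref{eq-equi}), at most $\theta|O|$ points of $O^*$ then satisfy $d_k(x)[\xi_k(x)]\in\Sigma$. In all cases,
\[
\#\{(x,z)\in O:d_{k-1}(x)\in\Sigma\}\le\sum_O\theta+|O\setminus O^*|.
\]
Divide by $|O|$ and integrate, using the invariance of $\lambda$. The last term contributes at most $2\mu(X\setminus Z_k)$, which is less than $4\cdot2^{-k}$.
\end{proof}

The lemma applies in particular to the diagonal coupling, for which $z=x$.

\subsection{Identifying the words}
The first step shows that finitely many coordinates of $a'_k$ nearly determine $d_k$, and that the same coordinates work for all large $k$.

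\begin{prop}\label{prop-code}
For every $\varepsilon>0$, there is a finite subgraph $\Delta\subset\Lambda'$ such that, for all large $K$, some map $\Psi_K:\Omega_K(\Delta)\to A_K$ satisfies
\[
\mu\{d_K=\Psi_K(a'_K|_\Delta)\}>1-4\varepsilon .
\]
\end{prop}
\begin{proof}
Choose $l\ge k_0$ with $5\cdot2^{-l}<\varepsilon$. There is a finite $\Delta\subset\Lambda'$ such that, for all large $K$, $d_l$ agrees with a $\B'_K(\Delta)$-measurable function outside a set of measure less than $\varepsilon$. Fix such a $K>l$. Let $\lambda$ be the coupling in which $x$ and $z$ lie in the same atom of $\B'_K(\Delta)$ and are independent given that atom. Then
\[
\lambda\{d_l(x)=d_l(z)\}>1-2\varepsilon .
\]
This coupling is invariant under $\Gamma_{m_K}$, and hence under $\Gamma_{m_k}$ for every $k\le K$.

For $l<k\le K$, apply Lemma \ref{lem-avg} with $\Sigma=\{d_k(z)[i]:0\le i<2r_k\}$. This set contains $d_{k-1}(z)$. When $d_k(x)\ne d_k(z)$, the integrand is at most $2^{-k}$ by Proposition \ref{prop-words}(b). Therefore
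\[
\lambda\{d_{k-1}(x)=d_{k-1}(z)\}\le\lambda\{d_k(x)=d_k(z)\}+5\cdot2^{-k}.
\]
Summing over $k$ gives $\lambda\{d_K(x)=d_K(z)\}>1-3\varepsilon$. On each atom of $\B'_K(\Delta)$, select a most likely value of $d_K$. Since $\sum_ip_i^2\le\max_ip_i$ for a probability vector, we obtain a function $\Psi$ with
\[
\mu\{d_K=\Psi(w,a'_K|_\Delta)\}>1-3\varepsilon,\qquad\text{where }w=(y'_1,\ldots,y'_{m_K}).
\]

It remains to remove $w$. Let $W$ be the intersection of this event with $Z_K$, so that $\mu(W)>1-4\varepsilon$. Choose $w_0$ with $\mu(W\mid w=w_0)>1-4\varepsilon$. Each $K$-cell contains exactly one point with $w=w_0$. Thus the cells for which this point lies in $W$ have total measure greater than $1-4\varepsilon$. Both $d_K$ and $a'_K$ are constant on each of these cells. Take $\Psi_K=\Psi(w_0,\cdot)$.
\end{proof}

\begin{prop}\label{prop-edge}
There is an edge $e'$ of $\Lambda'$ such that, almost surely, $a_k\edge e=a'_k\edge{e'}$ for all large $k$. Moreover, $\sum_k|t_k-t'_k|<\infty$.
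\end{prop}
\begin{proof}
Apply Proposition \ref{prop-code} with $\varepsilon=1/10$. For large $k\ge|\Delta|$, apply Lemma \ref{lem-avg} to the diagonal coupling, with $\Sigma=\Sigma_{\Psi_{k-1}}(a'_k|_\Delta)$. This set contains $\Psi_{k-1}(a'_{k-1}|_\Delta)$, so the left side exceeds $6/10$. The integrand is less than $1/4$ unless $a'_k|_\Delta$ imitates $d_k$, or $d_k$ is an edge triple of $a'_k|_\Delta$. By Proposition \ref{prop-words}(c),
\[
\frac6{10}<\frac14+\mu\{d_k\text{ is an edge triple of }a'_k|_\Delta\}+5\cdot2^{-k}.
\]
Since $\Delta$ is finite and does not depend on $k$, it has an edge $e'$ such that, with
\[
d'_k=a'_k\edge{e'}\qquad\text{and}\qquad Q_k=\{d_k=d'_k\},
\]
we have $\limsup_k\mu(Q_k)>0$.

Put $\Sigma_k=\{d'_k[i]:i\in J'_k\}$, which contains $d'_{k-1}$. Apply Lemma \ref{lem-avg} to the diagonal coupling, with $\Sigma=\Sigma_k$ off $Q_k$ and $\Sigma=\emptyset$ on $Q_k$. Proposition \ref{prop-words}(b) gives
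\[
\mu(Q_{k-1}\setminus Q_k)\le5\cdot2^{-k}\qquad(k\ge k_0).
\]
By the Borel--Cantelli lemma, the indicators of $Q_k$ converge almost everywhere to the indicator of a set $Q$, and $\mu(Q)>0$. Two points on the same orbit have the same $a_k$ and the same $a'_k$ for all large $k$. Hence $Q$ is invariant, and ergodicity gives $\mu(Q)=1$. This proves the first assertion.

Finally, apply Lemma \ref{lem-avg} to the diagonal coupling with $\Sigma=\Sigma_k$ everywhere. By Proposition \ref{prop-words}(b), the integrand is at most $2^{-k}$ off $Q_k$. On $Q_k$, a position in $J_k\setminus J'_k$ is counted only if its letter is repeated in the word $d_k$. There the integrand is at most $|J_k\cap J'_k|/r_k+2^{-k}$. Therefore
\[
\mu(Q_{k-1})\le\mu(Q_k)\Big(1-\frac{|j_k-j'_k|}{r_k}\Big)+5\cdot2^{-k}.
\]
Summing over $k$ shows that $\sum_k\mu(Q_k)|j_k-j'_k|/r_k<\infty$. Since $\mu(Q_k)\to1$ and $\sum_k1/r_k<\infty$, we conclude that $\sum_k|t_k-t'_k|<\infty$.
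\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are immediate, and (4)$\Rightarrow$(1) is Proposition \ref{prop-conj}. Assume (3). Proposition \ref{prop-edge} gives $\sum_k|t_k-t'_k|<\infty$.

Pair a vertex $v$ of $\Lambda$ with a vertex $v'$ of $\Lambda'$ if, almost surely, $a_k(v)=a'_k(v')$ for all large $k$. The labels of two distinct vertices of one graph agree with probability $1/N_k\to0$. So no vertex has two partners. By Proposition \ref{prop-edge}, the initial and terminal vertices of each edge of $\Lambda$ are paired with the initial and terminal vertices of an edge of $\Lambda'$. The same holds with the two graphs interchanged. As there are no isolated vertices, the pairing is a graph isomorphism. This proves (4).

The dynamical properties are given by Proposition \ref{prop-erg}. Since $\beta$ corresponds to the empty graph, which has no edge, Proposition \ref{prop-edge} also shows that $T_{\Lambda,t}$ is not $\varphi$-linked to $\beta$.
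\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Z}]
Apply Theorem \ref{thm-main} with $G=\Z$ and a rigid, weak mixing $\beta$ of zero entropy, for example a generic transformation. Fix $\Lambda\in\mathcal G$, and let $t$ range over the constant sequences.
\end{proof}

\begin{cor}
Let $G$ be infinite, finitely generated and amenable, and let $\varphi$ be a rate. No free action of any finitely generated group is $\varphi$-integrably orbit equivalent to every free ergodic action of $G$.
\end{cor}
\begin{proof}
Otherwise all members of the family in Theorem \ref{thm-main} would be $\varphi$-linked.
\end{proof}

\section{Classification and the filtrations of Vershik}
We now derive the consequences for classification, and compare the obstruction with earlier work on filtrations.

\subsection{Non-classification}
A Borel reduction between two relations is a Borel map under which a pair is related exactly when its image is. An equivalence relation is \emph{classifiable by countable structures} if it has a Borel reduction to isomorphism of countable structures in some countable language. An analytic set is \emph{complete} if every analytic set is its preimage under a Borel map. We use two known facts.
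\begin{itemize}
\item The set of pairs of isomorphic countable graphs is complete analytic \cite{FS}. This remains true within $\mathcal G$: orient each edge in both directions, and add one new vertex with an edge toward every old vertex.
\item The relation $E_2$ on $\{0,1\}^\N$, given by $\sum_k|x_k-x'_k|/k<\infty$, is not classifiable by countable structures. This follows from Hjorth's turbulence theorem \cite{Hj}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm-class}]
Choose a free ergodic $\beta$ of entropy $h$. A Bernoulli action will do if $h>0$, and a generic action will do if $h=0$ \cite{FW}. Let $\mathcal R$ be any relation, transitive or not, between conjugacy and the relation of being $\varphi$-linked. By Theorem \ref{thm-main}, for fixed $t$, the map $\Lambda\mapsto T_{\Lambda,t}$ reduces isomorphism on $\mathcal G$ to $\mathcal R$. For fixed $\Lambda$, the map $x\mapsto T_{\Lambda,(x_k/k)_k}$ reduces $E_2$ to $\mathcal R$. Hence $\mathcal R$ is not Borel, and it has no Borel reduction to isomorphism of countable structures.

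It remains to see that $\varphi$-integrable orbit equivalence is analytic. The free ergodic actions of entropy $h$ on $[0,1]$ form a Borel set. For such actions $T,T'$ and a measure preserving automorphism $\Theta$, the numbers
\[
\mu\{x:\Theta(T_gx)=T'_{g'}\Theta(x)\},\qquad g,g'\in G,
\]
are Borel functions of $(T,T',\Theta)$. The statement that $\Theta$ is a $\varphi$-integrable orbit equivalence is a Borel condition on these numbers. Projecting along $\Theta$ gives an analytic set, which is complete by the first reduction.
\end{proof}

\subsection{Filtrations}
The partitions into $m$-blocks form a decreasing sequence of partitions, or filtration. Vershik \cite{Ve} studied the orbit equivalences which preserve such a sequence exactly, and found that they have many classes. His invariants compare names modulo nested permutations of blocks. Proposition \ref{prop-words}(b) follows the mechanism of an example of Tsirelson, described in \cite{CL}, in which different states lead to nearly disjoint sets of states at the next step.

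A $\varphi$-integrable orbit equivalence need not preserve any chosen filtration. Lemma \ref{lem-blocks} says only that two filtrations are approximately interleaved, with gaps bounded in terms of $\beta$ and $\varphi$. The rigidity stages are longer than these gaps, and this is what makes the words invariant. There is no conflict with Dye's theorem, which allows the gaps to be chosen after the two actions are known.

Both inclusions in the definition of $Z_k$ were needed, so the argument uses the rate on both cocycles. We leave open which of these conclusions persist when only one cocycle is required to be $\varphi$-integrable.

\end{document}
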